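\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,braket}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\EV}{\mathbb{E}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\poly}{poly}
\newcommand{\vp}{\boldsymbol{\gamma},\boldsymbol{\beta}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Write}{\mathsf{Write}}
\newcommand{\Field}{\mathsf{Field}}
\newcommand{\Clear}{\mathsf{Clear}}

\title{The Quantum Approximate Optimization Algorithm\\ and Pure Spin Glasses at Explicit Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Quantum Approximate Optimization Algorithm (QAOA) was recently shown to approach the ground state energy of the Sherrington-Kirkpatrick (SK) model when the number of spins goes to infinity first and the number of layers $p$ second. That proof gives no bound on the depth needed for a given accuracy. For spin glasses with $q$-body couplings, $q\ge3$, it has been open whether the QAOA can match classical message passing at any depth independent of the size.

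Our main result addresses both questions. For every $q\ge2$, the standard QAOA with $p\le\exp(O(\epsilon^{-2}\log\epsilon^{-1}))$ layers comes within $\epsilon$ of the optimal message passing energy of the pure $q$-spin model in the infinite size limit. The parameters depend on neither the size nor the instance. For the SK model, the distance to the Parisi value at depth $p$ is therefore $O(\sqrt{\log\log p/\log p})$.
\end{abstract}

\section{Introduction}

The QAOA~\cite{FGG} looks for low energy strings by alternating $p$ times between a cost Hamiltonian and a transverse field. Adding layers cannot hurt, so the basic question is how much each layer buys. Mean-field spin glasses are a good place to ask, because their optimal energies and the performance of the best known classical algorithms are understood.

Farhi, Goldstone, Gutmann and Zhou~\cite{FGGZ} found a formula for the energy of the QAOA on the SK model at fixed $p$ and infinite size, proved concentration, and evaluated the formula up to $p=12$. They asked where and how fast the energy converges as $p$ grows, and what happens with multi-spin couplings. Faster and more general formulas followed~\cite{BFMVZ,BGMZ,spinboson,decoupling}, as did finite-size corrections~\cite{finite}, and numerical evaluation now reaches $p=160$. A preprint from OpenAI~\cite{OAI} proves the conjecture of~\cite{BFMVZ} that on the SK model the limit is the Parisi value. It states that its argument gives no quantitative bound on the depth. For $q\ge3$ the data in~\cite{decoupling} are consistent with convergence to the message passing threshold, but that convergence is assumed there and not proved.

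In this paper we prove a depth bound, and we prove it for every $q$. An accuracy $\epsilon$ costs a number of layers that is singly exponential in a power of $1/\epsilon$. To our knowledge this is the first rate of convergence for the SK model, and the first proof that the QAOA reaches the message passing energy when $q\ge3$. It does not establish the polynomial rate suggested by numerics.

The outline of the proof follows~\cite{OAI}. One simulates a classical message passing rule~\cite{Montanari,AMS} with the help of a longitudinal field, and then manufactures that field from an imperfect echo and selective rotations. Splitting the spins into small classes, reserving some as helpers, and omitting from each message the classes that requested it are also ideas of~\cite{OAI}. A depth bound needs more, because approximations nested inside one another can be very expensive. We add three things. First, we remove the field with a \emph{constant} factor in depth, at every order $q$. Second, we implement sharp thresholds at a cost polylogarithmic in the error. Third, we give a randomized way to borrow qubits that already hold data, in which old errors do not create new ones. No result of~\cite{OAI} is used in the proof.

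Sections~\ref{sec:QAOA} and~\ref{sec:SK} review the algorithm and the models, and Section~\ref{sec:results} states the results. Section~\ref{sec:phases} shows that the QAOA can simulate site-dependent phases. Section~\ref{sec:rule} sets up the classical rule, and Section~\ref{sec:run} turns it into a circuit. We close with a discussion in Section~\ref{sec:discussion}.

\section{The Quantum Approximate Optimization Algorithm (QAOA)}\label{sec:QAOA}

We regard a cost function $C(z)$ on $\{+1,-1\}^n$ as a diagonal operator, and put $B=\sum_jX_j$. The QAOA state with $p$ layers is
\begin{equation}
\ket{\vp}=e^{-i\beta_pB}e^{-i\gamma_pC}\cdots e^{-i\beta_1B}e^{-i\gamma_1C}\ket{+}^{\otimes n}.
\end{equation}
The parameters are arbitrary real numbers. We call $e^{-i\beta B}$ a mixer. Adjacent mixers can be merged, so the depth of any sequence of these gates is at most its number of cost gates.

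\section{The SK model and the pure $q$-spin models}\label{sec:SK}

For a set $e$ of spins write $z_e=\prod_{j\in e}z_j$. The pure $q$-spin model is
\begin{equation}
C^{(q)}(z)=c_q\sum_{|e|=q}J_ez_e,\qquad c_q^2=\frac{(q-1)!}{n^{q-1}},
\end{equation}
with independent standard normal $J_e$. The case $q=2$ is the SK model as normalized in~\cite{FGGZ}. We fix $q\ge2$ and write $C=C^{(q)}$. Constants in $O(\cdot)$ and $\poly(\cdot)$ depend only on $q$.

For the SK model, $\EV\min_zC(z)/n$ tends to $-\Pi_*=-0.763166\ldots$, given by the Parisi formula~\cite{Parisi,Talagrand,AC}. Montanari~\cite{Montanari} introduced incremental message passing to approach this value; see also~\cite{Herman} for a fully polynomial algorithm. El Alaoui, Montanari and Sellke~\cite{AMS} treated all $q$ and described the best such algorithm by a control problem. With $\mathsf B_t$ a standard Brownian motion, its value is
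\begin{equation}\label{eq:control}
\cE_q=\sup\Big\{\int_0^1\sqrt{(q-1)t^{q-2}}\;\EV[u_t]\,dt\ :\ \EV[u_t^2]=1\text{ for a.e. }t,\ \ \Big|\int_0^1u_t\,d\mathsf B_t\Big|\le1\text{ a.s.}\Big\},
\end{equation}
the supremum being over progressively measurable $u$.

Two known facts identify $\cE_q$. It equals the algorithmic threshold $\mathrm{ALG}_q$, the infimum of the Parisi functional over order parameters that need not be monotone, whenever that infimum is attained~\cite{AMS}. If the ordinary Parisi minimizer is strictly increasing, the infimum is attained and equals the magnitude of the ground state energy~\cite[Corollary~2.2]{AMS}. For the SK model the minimizer is strictly increasing, by Chen~\cite[Theorem~1.3]{Chen}; see also~\cite{OAIsupport}. Hence
\begin{equation}\label{eq:E2}
\cE_2=\Pi_*.
\end{equation}

For vectors in $\mathbb R^n$ we use $(u,v)=\frac1n\sum_ju_jv_j$ and $\|u\|^2=(u,u)$, and we extend $C$ multilinearly. A Gaussian $q$-tensor has injective norm $O(\sqrt n)$, by the usual net argument. So if $C'$ is the sum of a subset of the terms of $C$ chosen independently of $J$, then
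\begin{equation}\label{eq:lip}
\tfrac1n|C'(u)-C'(v)|+\|\nabla C'(u)-\nabla C'(v)\|\le\Lambda\|u-v\|\qquad\text{for all }u,v\in[-1,1]^n,
\end{equation}
where $\Lambda$ has bounded moments and is $O(1)$ with probability $1-o(1)$.

\section{Summary of Results}\label{sec:results}

The limit
\begin{equation}
V_p(\vp)=\lim_{n\to\infty}\EV_J\braket{\vp|C/n|\vp}
\end{equation}
exists for all parameters~\cite{FGGZ,BGMZ}. Let $\bar V_p$ be its infimum over the parameters.

\begin{theorem*}
For every $q\ge2$ there is a constant $\kappa_q$ such that for every $0<\epsilon<1/2$ there are
\begin{equation}
p\le\exp\big(\kappa_q\,\epsilon^{-2}\log\epsilon^{-1}\big)
\end{equation}
and parameters $(\vp)$, independent of $n$ and $J$, with $V_p(\vp)\le-\cE_q+\epsilon$.
\end{theorem*}

In particular the QAOA reaches $-\mathrm{ALG}_q$ under the same attainment condition as the classical algorithm of~\cite{AMS}. For the SK model no condition is needed.

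\begin{corollary*}[Rate for the SK model]
For $q=2$, as $p\to\infty$,
\begin{equation}\label{eq:rate}
0\le\bar V_p+\Pi_*\le O\Big(\sqrt{\frac{\log\log p}{\log p}}\Big).
\end{equation}
With the parameters of the Theorem, a single measurement gives a string with $C(z)/n\le-\Pi_*+2\epsilon$, with probability tending to one as $n\to\infty$.
\end{corollary*}

\begin{proof}[Proof of Corollary]
No state has energy below the ground state, which gives the lower bound. For the upper bound, use \eqref{eq:E2} and take $\epsilon$ to be a large constant times $\sqrt{\log\log p/\log p}$. The Theorem then needs at most $p$ layers. The last claim follows from the concentration result of~\cite{FGGZ}, which says that at fixed parameters the measured $C(z)/n$ tends to $V_p(\vp)$ in probability.
\end{proof}

\paragraph{Where the bound comes from}---
We use $k=O(1/\epsilon)$ rounds of message passing. There is no room to store the messages, so each one is recomputed whenever it is needed and then erased. This gives a recursion with $k$ levels. The innermost level needs an error that is doubly exponentially small in $k$. Because our cost is polylogarithmic in the error, each level still makes only $k^{O(k)}$ calls to lower levels. The total is $k^{O(k^2)}$.

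\section{Local phases at a constant cost in depth}\label{sec:phases}

Let $C^{(1)},\dots,C^{(q)}$ be independent, and let $\varphi_j^{(i)}$ be independent uniform angles, finitely many for each spin $j$.

\begin{defn}
An \emph{extended circuit} starts in $\ket+^{\otimes n}$ and has layers consisting of a diagonal gate followed by a mixer. The diagonal gate is either a gate of \emph{order} $r$, meaning $e^{-i\gamma C^{(r)}}$ with $1\le r\le q$, or a \emph{phase gate} $\exp(-im\sum_j\varphi^{(i)}_jZ_j)$ with $m$ an integer. Its \emph{value} is the limit of $\braket{C/n}$ averaged over couplings and phases.
\end{defn}

\subsection{The infinite size limit}

We use the spin-boson description of~\cite{spinboson,decoupling}. Let $\Phi(f)$ be the field operator on a bosonic Fock space with vacuum $\ket0$, and let $W(f)=e^{-i\Phi(f)}$. Then
\begin{equation}\label{eq:weyl}
\begin{gathered}
W(f)W(h)=e^{-i\im\langle f,h\rangle}W(f+h),\qquad \braket{0|W(f)|0}=e^{-|f|^2/2},\\
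W(h)^\dagger\Phi(f)W(h)=\Phi(f)-2\im\langle h,f\rangle.
\end{gathered}
\end{equation}
The \emph{single-site system} consists of one qubit, the Fock space and one copy of the phases. It starts in $\Omega=\ket+\otimes\ket0\otimes1$. Mixers and phase gates act on the qubit. If $U$ is the evolution before layer $t$, put
\begin{equation}
v_t=U^\dagger ZU\Omega,\qquad G_{st}=\langle v_s,v_t\rangle\qquad(1\le s,t\le p+1).
\end{equation}
A gate of order $r$ at layer $t$ acts as $W(\gamma_tZ\,v_t^{\otimes(r-1)})$. Tensor powers of different orders are orthogonal, and the zeroth power is a fixed unit vector. Only their inner products matter, so we can copy them isometrically into the one-particle space as they arise.

\begin{lemma}\label{lem:limit}
The value of an extended circuit is $-\frac2q\sum_t\gamma_t\im G_{t,p+1}^q$, summed over the layers of order $q$.
\end{lemma}

For the ordinary QAOA this is known, and~\cite{decoupling} proves it by a cavity argument. We include such an argument because our gates change from layer to layer.

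\begin{proof}
Insert complete sets of strings. Spin $j$ acquires a history $a_j=(a_{j,s})$, $s=\pm1,\dots,\pm(p+1)$, with $a_{j,p+1}=a_{j,-p-1}$. Put $\Gamma_{\pm t}=\pm\gamma_t$ and let $r_s$ be the order of layer $|s|$. After averaging, the histories have weight
\begin{equation}\label{eq:weight}
\prod_j\rho(a_j)\ \prod_r\prod_{|e|=r}\exp\Big[-\frac{c_r^2}2\Big(\sum_{s:\,r_s=r}\Gamma_s\prod_{j\in e}a_{j,s}\Big)^2\Big],
\end{equation}
where $\rho$ collects the initial state, the mixers and the averaged phase gates.

Give a function of the histories the norm equal to the sum of the absolute values of its monomial coefficients. This norm is submultiplicative. The sum of a monomial against \eqref{eq:weight} is an averaged matrix element of a unitary, so the sum of any function is bounded by its norm. The overlaps $R_{st}=\frac1n\sum_ja_{j,s}a_{j,t}$ have norm at most 1.

We claim that in the sum of any polynomial in the overlaps, each $R_{st}$ can be replaced in the limit by the single-site path average of $a_sa_t$. We claim the same when a fixed number of spins is deleted. By the norm bound the claim then extends to entire functions.

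The claim is trivial for $p=0$, and we use induction on $p$. By symmetry among the spins, a product of $d$ overlaps can be replaced, with error $O(1/n)$, by $\prod_{j\le d}a_{j,s_j}a_{j,t_j}$ on $d$ distinct spins. Up to $O(1/n)$ in norm, the factors of \eqref{eq:weight} that involve these spins equal
\begin{equation}\label{eq:cavity}
\prod_{j\le d}\rho(a_j)\exp\Big[-\frac12\sum_{s,t:\,r_s=r_t}\Gamma_s\Gamma_t\,a_{j,s}a_{j,t}\,R_{st}^{\,r_s-1}\Big],
\end{equation}
where $R$ now refers to the remaining spins. Only $|s|,|t|\le p$ occur here. The last layer of the remaining system therefore cancels by unitarity, and the induction hypothesis replaces $R$ by its limit. By \eqref{eq:weyl}, each factor in \eqref{eq:cavity} is then the path weight of the single-site system. This proves the claim.

Finally, Gaussian integration by parts shows that $\EV\braket{C/n}$ is the sum of $\frac iq\sum_{s:\,r_s=q}\Gamma_sR_{s,p+1}^q$ against \eqref{eq:weight}, up to $O(1/n)$. This gives the formula.
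\end{proof}

\subsection{Removing the extra gates}

\begin{lemma}\label{lem:remove}
The value of any extended circuit with $p$ layers is a limit of values of ordinary QAOA circuits with at most $10^{q-1}p$ layers.
\end{lemma}

We first remove the phase gates. The weight $\rho$ depends on the phases only through finitely many averages $\EV\exp(i\sum_in_i\varphi^{(i)})$ with integers $n_i$. Replace $\varphi^{(i)}_j$ by $\lambda^{i+1}J_j$, where $J_j$ is the coupling in $C^{(1)}$. These averages converge to their old values as $\lambda\to\infty$, and by \eqref{eq:cavity} so does the value of the circuit. All phase gates have now become gates of order 1.

It remains to show that if the lowest order present is $r-1$, with $2\le r\le q$, then it can be eliminated using gates of order $r$ and ten times as many layers. The picture, due to~\cite{OAI} for the SK model, is that an imperfect echo leaves a rare set of spins flipped, and these spins act as a source for the rest. They feel a very large field, so a weak gate can address them. Throughout this proof a parameter $\lambda$ tends to infinity, along a subsequence on which all the bounded inner products we use converge.

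\paragraph{Generic angles}---
Let $T$ be the set of layers of order $r-1$, and $t_0$ the first of them. In the original circuit put
\begin{equation}
e_t=\sum_{s\in T,\ s<t}\gamma_s\im G_{st}^{\,r-1}\qquad(t_0<t\le p+1).
\end{equation}
Each $e_t$ is analytic in the angles. If all angles vanish except $\gamma_{t_0}=\gamma$ and $\beta_{t_0}=\beta$, then $e_t=\gamma\im(\cos2\beta-ie^{-2\gamma^2}\sin2\beta)^{r-1}$, which is not identically zero. The value is continuous in the angles, so we may assume that every $e_t$ and every $\gamma_t$ is nonzero.

\paragraph{Displaced vectors}---
For a bounded one-particle vector $h$, an \emph{$h$-vector} is a sum of boundedly many terms
\[
\xi\otimes W(\varsigma\lambda h+u)\ket0,\qquad\varsigma=\pm1,
\]
with $\xi\in\mathbb C^2$ and $u$ bounded. It is \emph{aligned} if $Z\xi=\varsigma\xi$ in every term. Every $0$-vector can be written in aligned form. By \eqref{eq:weyl}, two terms whose displacements differ by order $\lambda$ have exponentially small overlap, even with a field operator between them.

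\paragraph{A selective rotation}---
Let $U$ be the evolution so far, $v=U^\dagger ZU\Omega$ and $f=v^{\otimes(r-1)}$. Suppose that
\begin{equation}\label{eq:split}
U\Omega=\psi+\chi/\lambda+o(1/\lambda),
\end{equation}
where $\psi$ is an aligned $af$-vector, $\chi$ is a $(d+af)$-vector, $a$ is a real constant, and $\im\langle d,f\rangle$ has a nonzero limit. We claim that for any $\alpha$, four gates of order $r$ together with mixers give a unitary $V$ with
\begin{equation}\label{eq:selective}
V=1+o(1/\lambda)\ \text{ on $af$-vectors},\qquad V=e^{i\alpha X}+o(1)\ \text{ on $(d+af)$-vectors}.
\end{equation}

Let $\sigma(\theta)=Z\cos\theta+Y\sin\theta$. A gate of angle $\tau_i/\lambda$, conjugated by a mixer, acts as $e^{-iA_i}$ with
\[
A_i=\frac{\tau_i}\lambda\,\sigma(\theta_i)\Phi(f^i),\qquad f^i=(v^i)^{\otimes(r-1)},\qquad v^i=U^\dagger V_i^\dagger\sigma(\theta_i)V_iU\Omega,
\]
where $V_i$ is the product of the preceding weak gates. We take $(\tau_3,\theta_3)=(-\tau_1,\theta_1)$ and $(\tau_4,\theta_4)=(-\tau_2,\theta_2)$.

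We first show by induction on $i$ that
\begin{equation}\label{eq:nu}
a\im\langle f,f^i\rangle=o(1/\lambda).
\end{equation}
We may assume $a\ne0$. If \eqref{eq:nu} holds for $j<i$, then \eqref{eq:weyl} shows that on $af$-vectors $A_j=O(1/\lambda)$ and $V_i=1-i\sum_{j<i}A_j+O(\lambda^{-2})$. Insert \eqref{eq:split} in $\langle v,v^i\rangle=\langle V_iZU\Omega,\sigma(\theta_i)V_iU\Omega\rangle$. The part quadratic in $\psi$ is
\[
\langle Z\psi,\sigma(\theta_i)\psi\rangle+i\sum_{j<i}\langle Z\psi,[A_j,\sigma(\theta_i)]\psi\rangle+O(\lambda^{-2}).
\]
The commutators are proportional to $X\Phi(f^j)$. Since $\psi$ is aligned, all terms containing $X$ or $Y$ are exponentially small, which leaves the real number $|\psi|^2\cos\theta_i$. The cross terms between $\psi$ and $\chi/\lambda$ are $o(1/\lambda)$. Indeed the displacements differ by $\pm\lambda d$ or $\pm\lambda(d+2af)$, up to bounded vectors, and both have length at least $\lambda|\im\langle d,f\rangle|$. This proves \eqref{eq:nu}.

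It follows that $v^i=U^\dagger\sigma(\theta_i)U\Omega+O(1/\lambda)$, so $f^3-f^1$ and $f^4-f^2$ tend to zero. Together with \eqref{eq:nu} this gives $A_1+A_3=o(1/\lambda)$ and $A_2+A_4=o(1/\lambda)$ on $af$-vectors. That is the first half of \eqref{eq:selective}.

Now let $\mu(\theta)=\lim\im\langle d+af,(U^\dagger\sigma(\theta)U\Omega)^{\otimes(r-1)}\rangle$. This is a trigonometric polynomial with $\mu(0)\ne0$. Choose $\theta_1$ and $\theta_2=\theta_1+\alpha/2$ away from its zeros, and let $\tau_i=\pi/(4\mu(\theta_i))$ for $i=1,2$. By \eqref{eq:weyl}, on a term with displacement $\varsigma\lambda(d+af)$ the gate $e^{-iA_i}$ acts in the limit as $\exp[2i\varsigma\tau_i\mu(\theta_i)\sigma(\theta_i)]$. The product of the four is $(\sigma(\theta_2)\sigma(\theta_1))^2=e^{i\alpha X}$ for either $\varsigma$. This proves \eqref{eq:selective}.

\paragraph{Replacing the layers}---
Put $a_t=\gamma_t/(2\sqrt{r-1})$ for $t\in T$. We make three changes, and all new cost gates have order $r$.
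\begin{enumerate}
\item Replace the gate at $t_0$ by a gate of angle $-\lambda a_{t_0}$, a mixer of angle $1/\lambda$, and a gate of angle $\lambda a_{t_0}$.
\item Replace the gate at any later $t\in T$ by a gate of angle $\lambda a_t$, a selective rotation $e^{i\pi X/2}$, and a gate of angle $-\lambda a_t$.
\item After the mixer of each layer $t\ge t_0$, insert a selective rotation that undoes that mixer, and also the rotation in item 2 if there was one.
\end{enumerate}
Each layer now has at most ten cost gates. From here on, $v_t$ refers to the new circuit at the start of the old layer $t$, while $G$ refers to the old circuit. Put $f_t=v_t^{\otimes(r-1)}$ and $d_t=2\sum_{s\in T,\,s<t}a_sf_s$. We show by induction that there is a unit vector $w$ such that at the start of each layer $t>t_0$, including $t=p+1$:
\begin{itemize}
\item[(I)] Equation \eqref{eq:split} holds with $\psi$ a $0$-vector and $\chi$ an aligned $d_t$-vector, and $Uw=Z\chi+o(1)$.
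\item[(II)] For $s,s'\le t$ we have $\langle v_s,v_{s'}\rangle\to G_{ss'}$ and $\langle w,v_s\rangle\to0$.
\end{itemize}
Note that (II) gives $\im\langle d_t,f_t\rangle\to e_t/\sqrt{r-1}\ne0$, as the selective rotations require.

Consider the first echo, and drop the subscript $t_0$. Define $w=U^\dagger YU\Omega$, with $U$ taken just before the small mixer. The second gate has $v'=v+2w/\lambda+O(\lambda^{-2})$ and $f'=v'^{\otimes(r-1)}$. The echo equals
\[
W(\lambda aZf')W(-\lambda aZf)-\frac i\lambda\,W(\lambda aZf')W(\lambda aZf)X+O(\lambda^{-2}).
\]
The first term is $W(\lambda aZ(f'-f))$ up to a phase, and its argument is bounded. The second produces $\chi/\lambda$, with $\chi$ an aligned $2af$-vector. Since $Y=-iZX$, we have $Uw=Z\chi+o(1)$ after the echo. For $s\le t_0$ the vector $Uv_s$ is a $0$-vector up to $o(1)$, so $\langle w,v_s\rangle\to0$.

Consider a later echo. Its first gate puts us in the situation of \eqref{eq:split} with $a=a_t$. By \eqref{eq:selective}, its last gate has
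\[
v'=v-\tfrac2\lambda U^\dagger Z\chi+o(1/\lambda)=v-2w/\lambda+o(1/\lambda).
\]
So on $0$-vectors this echo acts as $W(\lambda a_tZ(f-f'))$, up to a common phase and an error $o(1/\lambda)$. On a term of $\chi$ it flips the qubit and changes the displacement from $\varsigma\lambda d_t$ to $\varsigma\lambda(d_t+2a_tf_t)$.

Both kinds of echo therefore act on $0$-vectors as $W(\gamma_tZ\tilde f_t)$, up to a phase and $o(1)$, where
\begin{equation}
\tilde f_t=\frac1{\sqrt{r-1}}\sum_{i=0}^{r-2}v_t^{\otimes i}\otimes w\otimes v_t^{\otimes(r-2-i)}.
\end{equation}
By (II), $\langle\tilde f_s,\tilde f_t\rangle\to G_{st}^{\,r-2}$, and the $\tilde f$'s are asymptotically orthogonal to the $f$'s. These are exactly the inner products of independent gates of order $r-1$. Hence the inner products $\langle v_s,v_{t+1}\rangle$ converge to $G_{s,t+1}$. It follows that $|d_{t+1}|$ is bounded below, and so $\langle w,v_{t+1}\rangle=\langle Uw,ZU\Omega\rangle\to0$.

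This proves (II) at $t+1$ just before the rotation in item 3. That rotation is therefore available, with $a=0$, and it changes $v_{t+1}$ by $o(1)$. It returns the qubit in every term of $\chi$ to its aligned state, so (I) holds as well. Layers outside $T$ add only bounded displacements, and the same argument applies to them.

\paragraph{The value}---
Apply Lemma~\ref{lem:limit} to the new circuit. By (II), the contributions of the original gates converge to the original value. The new gates contribute only if $r=q$. In that case each weak gate contributes $O(1/\lambda)$, and each echo contributes
\[
O\big(\lambda|\langle v-v',v_{p+1}\rangle|\big)=O\big(|\langle w,v_{p+1}\rangle|\big)+o(1)=o(1).
\]
Doing this for $r=2,\dots,q$ proves Lemma~\ref{lem:remove}. \qed

\section{A message passing rule on blocks}\label{sec:rule}

It is convenient to maximize $C$ and change the sign at the end. Let $k$ be a large integer and $K\ge k^k$ a power of 4, fixed in Lemma~\ref{lem:rule}. Assign the spins independently and uniformly to $K$ \emph{blocks}. We reserve $O(k\sqrt K)$ blocks for later use. The set $\cW$ of the others consists of the \emph{working} blocks.

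Fix a control $u$ within $1/k$ of the supremum in \eqref{eq:control}. A \emph{step function} is a $\pm1$-valued function that depends on each of its arguments only through comparisons with $\poly(k)$ thresholds in $[-k-1,k+1]$.

\begin{lemma}\label{lem:step}
Fix a constant $c\ge3$. There are functions $f_\ell^a:\mathbb R^{\ell-1}\to[-1,1]$, for $a\in\cW$ and $1\le\ell\le k$, with the following properties. Each is an average of $K^2$ step functions. Each is uniformly within $O(k/K)$ of a $\poly(k)$-Lipschitz function $\bar f_\ell^a$ with values in $[-1,1]$. At independent standard normal arguments $g_1,\dots,g_{k-1}$,
\begin{align}
Q_{\ell m}&:=\frac1K\sum_{a\in\cW}\EV[f^a_\ell f^a_m]=\frac{\min(\ell,m)}k+O(k^{-c}),\label{eq:Q}\\
D_i&:=\frac1K\sum_{a\in\cW}\EV[g_if^a_k]=\sqrt k\int_{i/k}^{(i+1)/k}\EV[u_t]\,dt+O(k^{-c}).\label{eq:D}
\end{align}
\end{lemma}

\begin{proof}
Let $M_\ell=\int_0^{\ell/k}u\,d\mathsf B$ and $g_i=\sqrt k(\mathsf B_{(i+1)/k}-\mathsf B_{i/k})$. Then $M_\ell\in[-1,1]$ is a function of $g_1,\dots,g_{\ell-1}$ and of an independent variable $\omega$, consisting of the path on $[0,1/k]$ and the Brownian bridges. By the It\^o isometry, $\EV[M_\ell M_m]$ and $\EV[g_iM_k]$ are the main terms in \eqref{eq:Q} and \eqref{eq:D}.

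Put $h=k^{-c}$. For each shift $s\in\{0,\dots,K-1\}$, cut the line at the points $h(m+s/K)$, for integers $|m|\le k/h$. Resample $g_i$ from the normal law conditioned on the interval containing it, and include the randomness for this in $\omega$. The new variables $\hat g_i$ are independent standard normals with $\EV|g_i-\hat g_i|=O(h)$. Evaluate $M_\ell$ at $\hat g$ and round it to an average of $K$ signs, with error $O(1/K)$.

We couple the shifts as follows. Include in $\omega$ a uniform shift $s_0$, and use only the grid $s_0$ for the resampling. For fixed $\omega$ we obtain a function $H_\ell(g)$ that is constant on the cells of this grid. With $h'=h^3/k$, define
\[
f_\ell(g)=\frac1K\sum_{s=0}^{K-1}H_\ell\big(g+(sh'/K)(1,\dots,1)\big).
\]
This is an average of $K^2$ step functions. It equals $H_\ell(g)$ unless some $g_i$ is within $h'$ of a grid point, which has probability $O(kh'/h)=O(h)$. So the moments, averaged over $\omega$, are correct up to $O(h)$.

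The thresholds of the $K$ translates are at least $h'/K$ apart. Counting those that separate $g$ from $g'$ gives
\[
|f_\ell(g)-f_\ell(g')|\le\frac2{h'}\sum_i|g_i-g_i'|+\frac{2k}K.
\]
Hence $\bar f_\ell(g)=\inf_{g'}[f_\ell(g')+\frac2{h'}\sum_i|g_i-g_i'|]$ has the required properties. Finally, draw an independent $\omega$ for each $a\in\cW$. By Chebyshev's inequality some draw satisfies all of \eqref{eq:Q} and \eqref{eq:D}.
\end{proof}

\paragraph{Normalizing the fields}---
Let $\Sigma_{\ell m}=Q_{\ell m}^{\,q-1}$. Without the error in \eqref{eq:Q}, this matrix would have the Cholesky factor with entries
\[
L_{\ell i}=\sigma_i\quad(i\le\ell),\qquad\sigma_i^2=(i/k)^{q-1}-((i-1)/k)^{q-1},
\]
and its eigenvalues would lie between $k^{1-q}/4$ and $k$. Near such a matrix the Cholesky map has derivative $\poly(k)$, with an exponent that does not depend on $c$. So we can fix $c$ large enough that $\Sigma=LL^{\mathsf T}$ with $L$ lower triangular, $L_{\ell i}=\sigma_i+O(k^{-3})$ for $i\le\ell$, and $L^{-1}$ of norm $\poly(k)$. Now $k\sigma_i^2$ is the average of the monotone function $(q-1)t^{q-2}$ over $[(i-1)/k,i/k]$, and $|\EV u_t|\le1$. Therefore
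\begin{equation}\label{eq:target}
\sum_{i<k}L_{ki}D_i\ge\cE_q-O(1/k).
\end{equation}

\paragraph{The rule}---
Let $C^\circ$ consist of the terms of $C$ whose spins lie in $q$ distinct working blocks. For a set $E$ of excluded blocks we define messages $m_\ell^E\in[-1,1]^n$. They vanish outside $\cW\setminus E$. For a spin $j$ in a block $a\in\cW\setminus E$,
\begin{equation}\label{eq:rule}
x^E_{i,j}=\partial_jC^\circ\big(m_i^{E\cup\{a\}}\big),\qquad g^E_{i,j}=\sum_{i'\le i}(L^{-1})_{ii'}\,x^E_{i',j},\qquad m^E_{\ell,j}=f^a_\ell\big(g^E_{1,j},\dots,g^E_{\ell-1,j}\big).
\end{equation}
By induction on $\ell$, the message $m_\ell^E$ does not depend on any coupling that meets a block of $E$.

\begin{lemma}\label{lem:rule}
We can choose $K=k^{O(k)}$ so that the following hold as $n\to\infty$.
\begin{itemize}
\item[(a)] Let $|E|\le k$, $a\in\cW\setminus E$ and $i<k$. Given the blocks and the couplings that do not meet $a$, the $g^E_{i,j}$ for $j\in a$ are independent centered normals. Their variance lies in $[1/2,2]$ with probability $1-o(1)$.
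\item[(b)] $\liminf\EV C^\circ(m_k^\emptyset)/n\ge\cE_q-O(1/k)$.
\end{itemize}
\end{lemma}

\begin{proof}
Condition as in (a). A term of $C^\circ$ contains at most one spin of $a$, so the fields at different $j\in a$ are independent and Gaussian. For two messages $y,y'$ that exclude $a$,
\begin{gather}
\EV\big[\partial_jC^\circ(y)\,\partial_jC^\circ(y')\big]=c_q^2\sum_{e\ni j}y_{e\setminus j}\,y'_{e\setminus j}=(y,y')^{q-1}+O(1/K),\label{eq:cov}\\
\EV\big[(\partial_jC^\circ(y)-\partial_jC^\circ(y'))^2\big]\le(q-1)^2\|y-y'\|^2.\label{eq:diff}
\end{gather}
The sum is over the terms of $C^\circ$, and the error in \eqref{eq:cov} comes from tuples with a repeated block.

Let $\Delta_\ell$ be the largest of the numbers $|(m^E_i,m^E_{i'})-Q_{ii'}|$ and $\|m_i^E-m_i^\emptyset\|$ over $i,i'\le\ell$ and $|E|\le2k-\ell$. Put $\Delta_0=0$. By \eqref{eq:cov}, the arguments of $f^a_\ell$ in \eqref{eq:rule} have covariance within $\poly(k)(\Delta_{\ell-1}+1/K)$ of the identity. Their law is then equally close, up to a $\poly(k)$ factor, to the standard normal law in total variation. This controls the first kind of number. The second kind is controlled by \eqref{eq:diff} and the Lipschitz approximation in Lemma~\ref{lem:step}. The excluded blocks add $O(\sqrt{k/K})$. The law of large numbers now gives, with probability $1-o(1)$,
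\[
\Delta_\ell\le\poly(k)\,(\Delta_{\ell-1}+K^{-1/2}).
\]
So $\Delta_k\le k^{-k}$ for a suitable $K=k^{O(k)}$. This proves (a).

For (b), put $y_j=\bar f^a_k(g^\emptyset_{1,j},\dots,g^\emptyset_{k-1,j})$ for $j\in a\in\cW$, and $y_j=0$ elsewhere. By \eqref{eq:lip}, replacing $m_k^\emptyset$ by $y$ changes the energy per spin by $O(k/K)$. If $j\in e$, then $y_j$ depends on $J_e$ only through the explicit term in $x^\emptyset_{i,j}$. Gaussian integration by parts gives
\[
\EV C^\circ(y)=\EV\sum_{a\in\cW}\sum_{j\in a}\sum_{i<k}\frac{\partial y_j}{\partial x^\emptyset_{i,j}}\ c_q^2\sum_{e\ni j}\big(m_i^{\{a\}}\big)_{e\setminus j}\,y_{e\setminus j}.
\]
The derivatives are bounded by $\poly(k)$. The last factor is bounded, and with probability $1-o(1)$ it equals $\Sigma_{ik}+O(k^{1-k})$. Since $L^{-1}\Sigma=L^{\mathsf T}$, the sum over $i$ becomes $\sum_{i<k}L_{ki}\,\partial_i\bar f^a_k$. Using the total variation bound, we evaluate this at standard normal arguments, where $\EV\partial_i\bar f^a_k=\EV[g_i\bar f^a_k]$. Thus $\EV C^\circ(y)/n=\sum_{i<k}L_{ki}D_i+O(1/k)$, and \eqref{eq:target} finishes the proof.
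\end{proof}

\paragraph{Rounding to a string}---
For each $a\in\cW$ pick one of the $K^2$ step functions in $f^a_k$, uniformly and independently, and call it $F_a$. Let $z^F_j=F_a(g^\emptyset_{1,j},\dots,g^\emptyset_{k-1,j})$ for $j\in a$, and $z^F_j=1$ on the reserved blocks. Since $C^\circ$ is linear in each block, the average of $C^\circ(z^F)$ over these choices is $C^\circ(m_k^\emptyset)$. For a fixed string, $C-C^\circ$ is Gaussian with variance $O(nk/\sqrt K)$, so its expected maximum modulus over all $2^n$ strings is $O(n/k)$. Hence
\begin{equation}\label{eq:round}
\liminf_{n\to\infty}\EV\,C(z^F)/n\ge\cE_q-O(1/k),
\end{equation}
where the expectation includes the choice of the $F_a$.

\section{Running the rule with an extended circuit}\label{sec:run}

We now prepare $z^F$ with $P=k^{O(k^2)}$ gates. We use the precisions
\begin{equation}
\delta_k=e^{-k^3},\qquad\delta_{\ell-1}=\delta_\ell^{1000}\qquad(\ell=k,\dots,0),
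\end{equation}
so every $\log(1/\delta_\ell)$ is $e^{O(k)}$. We write $x\lesssim y$ for $x\le k^{O(k^2)}y$. For large $k$, such a factor is smaller than any fixed negative power of any $\delta_\ell$. In this section $k$ is fixed, $o(1)$ refers to $n\to\infty$, and we discard events of probability $o(1)$.

\subsection{Conditional flips}

Write $R(x)=e^{-ixZ}$ for a rotation of one qubit. We need the following form of quantum signal processing, due to Low and Chuang~\cite{LC}. For real $\tau$ and $0<\eta<1/2$, there is a product of $O(|\tau|+\log\eta^{-1})$ gates, each either $R(x/2)$ or an $X$ rotation independent of $x$, that is within $\eta$ of $R(\tau\sin x)$ for all real $x$.

\begin{lemma}\label{lem:sign}
For any $\theta$ and $0<\delta<1/2$, there is a product of $\poly(\log\delta^{-1})$ gates that is within $\delta$ of $R(\theta\sgn\sin x)$ whenever $|\sin x|\ge\delta$. Each gate is an $X$ rotation independent of $x$, or $R(mx/2)$ with $m$ an integer and $|m|\le3\delta^{-2}$.
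\end{lemma}

\begin{proof}
We may assume $|\theta|\le\pi$. Let $N=\lceil\log_2\delta^{-1}\rceil$. Call a function $y(x)$ \emph{available} if every $R(\gamma y)$ can be approximated within $\eta$, uniformly in $x$, by $\poly(N,|\gamma|,\log\eta^{-1})$ allowed gates. The functions $a_j=\sin(3^jx)$, $0\le j\le N$, are available. Sines of available functions are available, and so are linear combinations with $\poly(N)$ terms and coefficients. We nest these operations only a bounded number of times.

In particular, odd trigonometric polynomials of size $\poly(N)$ in two available functions are available. By Fej\'er approximation, they approximate to any accuracy $1/\poly(N)$ any function that is odd under $(y,y')\to(-y,-y')$ and $\poly(N)$-Lipschitz on a box of side $\poly(N)$. Using this twice gives an available $\tilde y$ within $1/4$ of
\[
y=\sum_{j=0}^N\sgn(a_j)\big(|a_j|-|b_j|\big)_+,\qquad\text{where}\quad b_j=3\sum_{i<j}a_j\big(|a_i|-\tfrac12\big)_+.
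\]

The $j$th term of $y$ vanishes unless $|a_i|<5/6$ for all $i<j$. In that case $a_j$ has the sign of $a_0$, because $a_{i+1}=a_i(3-4a_i^2)$. The same identity shows that $|a_i|$ at least doubles while it is at most $1/2$. So if $|a_0|\ge\delta$ there is a first $j\le N$ with $|a_j|>1/2$, and its term equals $a_j$. Hence $\tilde y$ has the sign of $\sin x$, and $1/4\le|\tilde y|\le N+2$.

Take an odd square wave of period $4(N+2)$, smooth it with a Gaussian of width $1/\poly(N)$, and truncate its Fourier series at degree $\poly(N)$. The result is within $\delta/10$ of the sign function on this range. Applying it to $\tilde y$ completes the proof.
\end{proof}

Suppose now that we have all fixed single-qubit unitaries, and the \emph{signal gates} $R(\gamma y)$ for some real number $y$. Apply Lemma~\ref{lem:sign} with $x=\delta(y-\tau)$ and precision $\delta^2/2$. For small $\delta$ this gives $R(\theta\sgn(y-\tau))$ whenever $\delta\le|y-\tau|\le1/\delta$, using $|\gamma|\le\delta^{-4}$. We call a site \emph{marginal} if one of its comparisons falls outside this range.

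Signs can be multiplied at additive cost, since for $s,s'=\pm1$
\begin{equation}\label{eq:mult}
R(\theta ss')=e^{-i\pi sX/4}\,e^{-i\theta s'Y}\,e^{i\pi sX/4}.
\end{equation}
A step function $F$ of at most $k$ signals is a linear combination of $k^{O(k)}$ products of at most $k$ signs. So we can apply $R(\pi(1-F)/4)$ and conjugate it by a Hadamard gate. Up to a phase, this flips the qubit exactly when $F=-1$. We call this a \emph{conditional flip at precision $\delta$}. It uses $k^{O(k)}\poly(\log\delta^{-1})$ gates, and its error is $\lesssim\delta$ at sites that are not marginal.

\subsection{Elementary gates}

An error that is small on each qubit is not small in operator norm on $n$ qubits. We measure errors instead by the number of bits they change. Polynomial approximations were used for a related purpose in~\cite{AM}.

\begin{defn}
A unitary is \emph{$\delta$-light} if it is within $o(1)$, in operator norm, of a combination of Pauli strings of weight at most $\delta n$. It is \emph{$\delta$-short} in a product basis if it is within $o(1)$ of an operator that only connects basis strings at Hamming distance at most $\delta n$.
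\end{defn}

A light unitary is short in every product basis, and the parameters add under products.

\begin{lemma}\label{lem:light}
(a) Let $H$ be Hermitian with norm at most $\delta n$. Then $e^{-iH}$ is $O(\delta)$-light if $H$ is a sum of terms on at most $q$ qubits. It is $O(\delta)$-short if $H$ is a sum of terms that each change at most one bit.

(b) Let $U$ be $\delta^2$-light, with $\delta$ small, and let $M\ge1$. Suppose that the unitary $V$ satisfies $VSV^\dagger=Se^{-iH_S}$ for every Pauli string $S$ of weight at most $\delta^2n$, where $H_S$ has norm at most $M\delta n$. Then $VUV^\dagger$ is $O(M\delta)$-light if all $H_S$ are of the first kind in (a), and $O(M\delta)$-short if all are of the second kind.
\end{lemma}

\begin{proof}
The Taylor polynomial of $e^{-iH}$ of degree $\lceil8\delta n\rceil$ has error at most $e^{-\delta n}$. This gives (a). For (b), expand the approximation of $U$ in Pauli strings. There are at most $e^{\delta n/2}$ of them, with coefficients at most 2. Replace each $e^{-iH_S}$ by its Taylor polynomial. The total error is at most $2e^{\delta n/2}e^{-M\delta n}$.
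\end{proof}

We mostly apply (a) to a product $\bigotimes_ju_j$ of single-qubit unitaries with $\sum_j\|u_j-1\|\le\delta n$, in operator norm. Such a product is $O(\delta)$-light. If the $u_j$ are controlled by other bits, it is $O(\delta)$-short on the control strings for which the bound holds, and it changes only target bits.

\paragraph{Local gates}---
Give spin $j$ the labels $s_j^{(i)}=\sgn\sin2\varphi_j^{(i)}$. Conjugation by $X_j$ preserves the initial state and the mixers. It reverses the phases of spin $j$ and the couplings that contain $j$. So we may assume, without changing any value, that $s_j^{(0)}=1$ for all $j$. The other labels remain independent fair signs, and $J$ keeps its law. We use $\log_2K$ labels to define the blocks, and call the rest \emph{masks}.

Lemma~\ref{lem:sign} at precision $\delta_{-1}$ turns phase gates and mixers into $R(\theta s^{(i)}_j)$ on every qubit. With $i=0$ this provides all uniform single-qubit unitaries. The indicator of a union $A$ of blocks is a combination of $K$ products of labels. So \eqref{eq:mult} gives the \emph{local gates} $\exp(-i\theta\sum_{j\in A}s_j\sigma_j)$, where $\sigma$ is a Pauli matrix and $s$ is a mask or 1. Each costs $k^{O(k)}$ layers, and its error is light with parameter $\lesssim\delta_{-1}$.

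\paragraph{Coupling gates}---
For disjoint unions of blocks $A_1,\dots,A_q$, let $C_{A_1\cdots A_q}$ consist of the terms with one spin in each. If $X_I$ flips the sets $A_i$ with $i\in I$, then
\begin{equation}\label{eq:isolate}
C_{A_1\cdots A_q}=2^{-q}\sum_{I\subseteq\{1,\dots,q\}}(-1)^{|I|}X_ICX_I.
\end{equation}
So the \emph{coupling gate} $\exp(-i\gamma C_{A_1\cdots A_q})$ is a product of $2^q$ cost gates and some local gates. We move the errors of the local gates to the end using Lemma~\ref{lem:light}(b). There $H_S=\gamma(SC'S-C')$, with $C'$ a partial sum of \eqref{eq:isolate}, and \eqref{eq:lip} gives $M=O(1+|\gamma|)$. All our angles will be $\lesssim\delta_1^{-4}$. The error is then light with parameter $\lesssim\delta_1^{-4}\delta_{-1}^{1/2}$.

\paragraph{Transfer gates}---
A \emph{transfer gate} is a conditional flip on $A_1$, at a precision $\delta\ge\delta_1$, according to the sign of $\alpha\,\partial_jC_{A_1\cdots A_q}(z)-\tau_j$. Here $\alpha\lesssim1$ is a constant and $\tau$ is a linear combination of masks. It is built from local and coupling gates, and again we move their errors to the end.

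Any partial product $V$ of the error-free gates is a product unitary on $A_1$ controlled by the other bits. The same is then true of $(SVS)V^\dagger$ for a Pauli string $S$. If $S$ has weight at most $\eta^2n$, then by \eqref{eq:lip} the distances of its factors from 1 have sum $\lesssim\delta_1^{-4}\eta n$. So Lemma~\ref{lem:light}(b) applies, in any product basis that is computational on $A_1,\dots,A_q$.

In summary, \emph{each elementary gate equals its error-free version followed by a $\delta_0$-short error.} By Lemma~\ref{lem:light}(a), on strings with at most $\eta n$ marginal sites, an error-free transfer gate performs the classical flips up to $\lesssim(\eta+\delta)n$ further changes in its target.

\subsection{The circuit}

The reserved blocks are $q-2$ \emph{anchors} of one block each, and \emph{pools} $A_{\ell,i}$ of $\sqrt K$ blocks each, for $1\le\ell<k$ and $1\le i<q$. When they are not in use they are meant to hold $+1$.

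A block can send a message only if it first holds a known string, but it may already contain part of the output. We move its contents into a pool. The storage is a bidirectional associative memory~\cite{Kosko}, and the purpose resembles that of catalytic computation~\cite{catalytic}. For a pool $A$ and a working block $b$, let $y^A$ and $y^b$ be the gradients of $C_{A,b,\text{anchors}}$ with respect to the spins of $A$ and of $b$. We scale each by a constant so that, at a fixed string, its entries have variance $1+o(1)$.

\paragraph{$\Clear(b,A)$ at precision $\delta$}---
This routine has three steps.
\begin{enumerate}
\item[(i)] Multiply the bits of $b$ by a fresh mask.
\item[(ii)] Flip each $l\in A$ for which $y^A_l<0$.
\item[(iii)] Flip each $j\in b$ for which $y^b_j<\tau_j$. Here $\tau_j=\sum_{i=1}^{\lceil\log_2\delta^{-1}\rceil}2^{-i}s_j^{[i]}$, and the $s^{[i]}$ are fresh masks.
\end{enumerate}
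Steps (ii) and (iii) are transfer gates. To undo the routine we run (iii), (ii), (i) with the same masks.

\paragraph{$\Write_\ell(a,E,F)$}---
This is the conditional flip on block $a$, at precision $\delta_\ell$, by the step function $F(g^E_{1,j},\dots,g^E_{\ell-1,j})$. By \eqref{eq:rule}, each signal gate is a product of gates $\exp(-i\gamma\sum_{j\in a}x^E_{i,j}Z_j)$ with $i<\ell$ and $|\gamma|\lesssim\delta_\ell^{-4}\le\delta_{i+1}^{-4}$. For each of these we call $\Field_i(a,E,\gamma)$.

\paragraph{$\Field_\ell(a,E,\gamma)$}---
Run one \emph{round} for every set $\{b_1,\dots,b_{q-1}\}$ of working blocks outside $E\cup\{a\}$, and every choice of step functions $F_i$ from the $K^2$ that make up $f^{b_i}_\ell$. A round computes, uses and erases its messages, as in reversible computation~\cite{Bennett}:
\begin{enumerate}
\item Run $\Clear(b_i,A_{\ell,i})$ at precision $\delta_\ell$ for each $i$.
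\item Run $\Write_\ell(b_i,E\cup\{a\},F_i)$ for each $i$.
\item Apply the coupling gate for $C_{a\,b_1\cdots b_{q-1}}$ with angle $\gamma K^{-2(q-1)}$.
\item Repeat step 2.
\item Undo step 1.
\end{enumerate}
The \emph{intended} action of a round is the $Z$ rotation of block $a$ that step 3 would give if each $b_i$ held exactly the values of $F_i$. By multilinearity, these actions multiply to $\exp(-i\gamma\sum_{j\in a}x^E_{\ell,j}Z_j)$.

\paragraph{The whole circuit and its depth}---
Rotate every qubit from $\ket+$ to $Z=1$. Then run $\Write_k(a,\emptyset,F_a)$ for each $a\in\cW$.

A $\Field$ call has $K^{O(1)}$ rounds. Each conditional flip has $k^{O(k)}$ steps, because every $\log(1/\delta_\ell)$ is $e^{O(k)}$. So a call at level $\ell$ consists of $k^{O(k)}$ layers and $k^{O(k)}$ calls at lower levels. These counts do not depend on $\gamma$. The total is
\begin{equation}\label{eq:P}
P=k^{O(k^2)}.
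\end{equation}

\subsection{Controlling the errors}

We use the computational basis, except on blocks where a $\Write$ is in progress. On such a block we let the basis move with the intended single-qubit gates of that $\Write$, including the intended action of each round. This is a product basis that does not depend on the masks. During $\Field_\ell(a,E,\gamma)$ the moving blocks are $E\cup\{a\}$, and no error-free gate touches $E$.

We will say that part of the circuit \emph{takes each string $z$ into a set $\mathcal R(z)$}. This means that some operator of norm at most $1+o(1)$ maps each $z$ into the span of $\mathcal R(z)$, and agrees with that part of the circuit, on the state entering it, up to an error that tends to zero in probability. Such statements compose, since the number of gates does not depend on $n$. They allow us to project out strings of total weight $o(1)$. In this way we can follow one string at a time and ignore phases.

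\begin{lemma}\label{lem:run}
For large $k$, the calls in the circuit act on strings as follows.
\begin{itemize}
\item[(a)] $\Write_\ell$ makes its prescribed flips, up to $\lesssim\delta_\ell n$ other changes.
\item[(b)] A round at level $\ell$ changes at most $\delta_\ell^{1/20}n$ bits outside the receiving block $a$.
\item[(c)] $\Field_\ell$ changes at most $\delta_{\ell+1}n$ bits.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on the order in which calls and rounds finish.

For (a), the local gates and the lower calls change $\lesssim\delta_\ell n$ bits in all, by (c). By Lemma~\ref{lem:rule}(a) the number of marginal sites is $\lesssim\delta_\ell n$. At the end, the moving basis therefore differs from the flipped computational basis by a product unitary whose factors have total distance $\lesssim\delta_\ell n$ from 1. Lemma~\ref{lem:light}(a) now gives (a).

Now consider a round, and put $\delta=\delta_\ell$. The anchors have been changed only by errors of elementary gates, so they contain $\lesssim\delta_0n$ minus signs. The pools of level $\ell$ have been changed only by such errors and by finished rounds of level $\ell$. By (b), they contain $\lesssim\delta^{1/20}n$ minus signs. We will repeatedly use this consequence of \eqref{eq:lip}:
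\begin{equation}\label{eq:cheb}
\text{changing $\eta n$ bits moves $\lesssim\eta\theta^{-2}n$ entries of $y^A$ or $y^b$ by more than $\theta$.}
\end{equation}
Also by \eqref{eq:lip}, only $\lesssim\delta^2n$ sites can be marginal because their field is too large.

\emph{Typical strings.} Fix a starting string, a sender $b$ and its pool $A$. Let $\zeta$ be the contents of $b$ multiplied by the mask, and $\pi$ the contents of $A$. With the anchors set to $+1$, define
\[
y=y^A(\zeta),\qquad t=\sgn y,\qquad y^\circ=y^b(t),\qquad y'=y^b(\pi t),
\]
where $\pi t$ is the bitwise product. Call the string \emph{typical} if for every sender:
\begin{itemize}
\item[(T1)] for $\theta=2\delta$ and for $\theta=\delta^{1/16}$, only $O(\theta)n$ entries have $|y_l|\le\theta$;
\item[(T2)] at most $\delta n$ sites have $\zeta_jy^\circ_j<3$;
\item[(T3)] only $O(\delta^{1/4})n$ sites have $|y'_j-\tau_j|\le\delta^{1/4}$.
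\end{itemize}
The mask makes $\zeta$ uniform and independent of $J$ and of the starting string. With the anchors at $+1$, the couplings between $A$ and $b$ form a matrix $\Gamma$ of independent centered normals of equal variance. The entries of $y$ are then independent normals, which gives (T1) with probability $1-o(1)$.

For (T2), split each row of $\Gamma$ into its part along $\zeta$, which determines $t$, and an independent remainder. The first part contributes $\sqrt{2|A|/(\pi|b|)}+o(1)\ge K^{1/4}/2$ to every $\zeta_jy_j^\circ$, where in this one formula $\pi$ is the usual constant. The remainder contributes a standard normal vector projected orthogonally to $\zeta$. So the fraction of failures is at most $e^{-\sqrt K/10}+o(1)$, which is less than $\delta$. The conditional probability, given $J$ and the blocks, that (T1) or (T2) fails does not depend on the starting string.

For (T3), condition on everything except $\tau$. The $\tau_j$ are independent and uniform on a grid in $[-1,1]$ of spacing at most $2\delta$. Hoeffding's inequality gives (T3), uniformly in $y'$.

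The state entering the round does not depend on the fresh masks. Its expected weight on atypical strings is therefore $o(1)$, and we project them out.

\emph{The data are restored.} At step (ii) of $\Clear$, the controls are within $\lesssim\delta_0n$ bits of their nominal values. By \eqref{eq:cheb} and (T1), the pool becomes $\pi t$ up to $\lesssim\delta n$ errors. At step (iii), only $\lesssim\delta^{1/2}n$ fields then differ from $y'$ by more than $\delta^{1/4}/2$. By (T3), block $b$ is multiplied by $\sgn(y'-\tau)$ up to $\lesssim\delta^{1/4}n$ errors.

By (a), the prescribed flips in steps 2 and 4 cancel, and steps 2 to 4 change $\lesssim\delta n$ bits outside $a$. So when (iii) is repeated, block $b$ is again multiplied by $\sgn(y'-\tau)$ up to $\lesssim\delta^{1/4}n$ errors. It now holds $\zeta$ to that accuracy. When (ii) is repeated, only $\lesssim\delta^{1/8}n$ fields differ from $y$ by more than $\delta^{1/16}/2$. By (T1), the pool returns to $\pi$ up to $\lesssim\delta^{1/16}n$ errors. Removing the mask proves (b). This argument did not use the bound on the minus signs in $\pi$, which is why errors in a pool only add from round to round.

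\emph{The message is accurate.} By \eqref{eq:cheb}, only $\lesssim\delta^{1/20}n$ sites have $|y'_j-y_j^\circ|>1$. By (T2) and $|\tau_j|\le1$, we have $\sgn(y'_j-\tau_j)=\zeta_j$ at all but $\lesssim\delta^{1/20}n$ sites. So step 1 sets each sender to $+1$, and step 2 sets it to the values of $F_i$, up to $\lesssim\delta^{1/20}n$ errors. By \eqref{eq:lip}, the angles applied to block $a$ in step 3 differ from the intended ones by a total of
\[
\lesssim|\gamma|\,\delta_\ell^{1/40}\,n\lesssim\delta_{\ell+1}^{-4}\,\delta_{\ell+1}^{25}\,n.
\]
Lemma~\ref{lem:light}(a) gives the same bound on the number of bits of $a$ that change in this step. Adding (b) and the elementary errors, and summing over the rounds, proves (c).
\end{proof}

\begin{proof}[Proof of the Theorem]
By Lemma~\ref{lem:run}(a), the final state is supported, up to $o(1)$, on strings within $\lesssim\delta_kn$ bits of $z^F$. By \eqref{eq:lip}, its expected energy per spin is within $1/k$ of that of $z^F$ for large $n$. There are finitely many choices of the $F_a$. Each gives an extended circuit that does not depend on $n$ and has a value by Lemma~\ref{lem:limit}. By \eqref{eq:round}, one of these values is at least $\cE_q-O(1/k)$.

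By Lemma~\ref{lem:remove} and \eqref{eq:P}, some ordinary QAOA circuit with $10^{q-1}P=\exp(O(k^2\log k))$ layers has value at least $\cE_q-O(1/k)$. Since $J$ and $-J$ have the same law, reversing the signs of all the $\gamma$'s reverses the sign of the value. Taking $k$ to be a large enough multiple of $1/\epsilon$ proves the Theorem.
\end{proof}

\section{Discussion}\label{sec:discussion}

The QAOA has only two global controls and no work qubits. We have shown that this is enough to match incremental message passing on every pure spin glass, at an explicit depth. For even $q$ one should not expect more at fixed depth. The value $\mathrm{ALG}_q$ is a barrier for Lipschitz algorithms~\cite{HS}, and the same barrier applies to the QAOA on the corresponding sparse problems~\cite{CHM}.

The rate \eqref{eq:rate} is far from the decay of about $p^{-0.88}$ fitted to the SK data in~\cite{spinboson}. Our exponential cost comes from recomputing messages that we have no room to store, and a polynomial bound remains open. We bound the number of layers but not the size of the angles, which grow in the limits taken in Lemma~\ref{lem:remove}. Nor do we say how large $n$ must be. Our circuits thus say little about the smooth schedules found by numerical optimization. Finally, \eqref{eq:isolate} isolates a single interaction only because all terms have the same order. It would be interesting to remove this restriction and treat mixed models.

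\end{document}
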